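\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,cite,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{TA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

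\begin{document}

\title[Control of Schr\"odinger Maps]{Global Exact Control of
Schr\"odinger Maps into K\"ahler--Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two smooth maps from a closed Riemannian manifold into a
K\"ahler--Einstein manifold of nonzero scalar curvature can be joined
by a locally forced Schr\"odinger map, in any prescribed time, if and
only if they are homotopic. The control region is subject to two
conditions on geodesics and may have arbitrarily small volume.
Dissipation in that region smooths the flow and stabilizes short
waves, whose mean effect is a drift given by the Ricci tensor of the
target.
\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

Let $M$ be a closed connected Riemannian manifold of dimension
$d\geq1$ and let $(\cN,J,h)$ be a connected K\"ahler manifold of
complex dimension $n$. Our subject is the Schr\"odinger map equation
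\begin{equation}\label{SM}
\p_tu=J\tau(u),\qquad u:[0,T]\times M\to\cN,
\end{equation}
where $\tau(u)$ is the tension field. This is the Hamiltonian flow of
the Dirichlet energy. It is the linear Schr\"odinger equation when
$\cN=\C$ and the Landau--Lifshitz equation $\p_tu=u\times\Delta u$
when $\cN=\mathbb S^2$. In holomorphic coordinates it reads
\[
\p_tz=i\Delta z+i\Gamma(z)(\nabla z,\nabla z),
\]
so the nonlinearity loses a derivative, which the linear flow on a
compact manifold does not recover.

Smooth data give rise to smooth solutions for a short time
\cite{SSB,DW}. Maps from the circle into a Riemann surface exist
globally \cite{RRS}, whereas maps from the plane into $\mathbb S^2$
may blow up \cite{MRR}.

Given an open set $\omega\subset M$, consider
\begin{equation}\label{SMF}
\p_tu=J\tau(u)+f,\qquad \supp f\subset[0,T]\times\omega,
\end{equation}
where the control $f$ is a vector field along $u$. Every solution is a
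homotopy between its end states. This leads to two questions.

\medskip
{\bf Global Control Problem.}
Are any two homotopic maps $u_0,u_1:M\to\cN$ the end states of a
solution to \eqref{SMF}?

\medskip
{\bf Small Time Problem.}
If so, may $T>0$ be prescribed independently of $u_0$ and $u_1$?
\medskip

For wave maps on the circle, Coron, Krieger and Xiang answered the
first question for spheres \cite{CKX1} and then for general targets.

\begin{TA}\cite{CKX2}
Let $\omega\subset\T$ be open and nonempty, and let the target be a
closed orientable Riemannian manifold. For each $E>0$ there is $T>0$
such that any two homotopic states of energy less than $E$ are joined
in time $T$ by a wave map forced in $\omega$.
\end{TA}

They name Schr\"odinger maps as a model for which global control
should be investigated. They also ask, for wave maps, about higher
dimensional domains, where singularities form, and about control times
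independent of the data. The harmonic map heat flow on the circle is
treated in \cite{CX}.

For the linear Schr\"odinger equation, exact control holds in any time
under the geometric control condition \cite{Leb}. Semilinear equations
are controlled for large data and large time in \cite{DGL,Lau}. For
Hamiltonian nonlinearities containing derivatives, the theorems of
Baldi, Haus and Montalto \cite{BHM} on $\T$ and of Iandoli and Niu
\cite{IN} on $\T^d$ require small data. Jiao and Tai \cite{JT}
recently controlled the parabolic Landau--Lifshitz--Gilbert equation
from $\T^2$ to $\mathbb S^2$ under a small energy or a hemisphere
condition. We know of no published answer to either problem for
\eqref{SMF} with a curved target.

We solve both problems when $\cN$ is Einstein and not Ricci-flat. No
symmetry of $M$ or $\cN$ is needed. The control region is required to
satisfy the following.
\begin{itemize}
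\item[(G1)] Every geodesic ray of $M$ meets $\omega$.
\item[(G2)] Every point of $M\setminus\omega$ lies on an injective
geodesic segment which has both endpoints in $\omega$ and contains no
point conjugate to its initial point.
\end{itemize}
Condition (G1) is the geometric control condition, and on a flat torus
it implies (G2). On an arbitrary $M$, both hold for any neighborhood
of the $(d-1)$-skeleton of a sufficiently fine triangulation.

Our starting point is the method of Flores and Smith \cite{FS} for the
fifth order KdV equation, which builds on work of Linares and Rosier
\cite{LR}. Part of the control is spent on a localized dissipation
whose order is one less than that of the dispersion. The regularity
gained in $\omega$ propagates to the whole domain, and the derivative
loss is then overcome by the contraction principle. Here the
dissipation is $\chi(1-\Delta)^{1/2}\chi$ with
$\chi\in C_0^\infty(\omega)$, and the gain is half a derivative.

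To reach large data we use this gain a second time, to stabilize a
wave of frequency $\la$ and amplitude $\la^{-1/2}$ which travels from
$\omega$ to $\omega$. Such a wave exerts a force of order one on the
underlying map through the curvature of $\cN$. Averaging over its
polarization replaces the curvature by the Ricci tensor. For an
Einstein target the averaged equation is therefore
\begin{equation}\label{DRIFT}
\p_tu=J\tau(u)+du(X),
\end{equation}
with $X$ a vector field along the rays. One wave yields only a small
$X$. However, the strength of the smoothing effect does not depend on
the drift already present, so the construction may be repeated until
$X$ sweeps any part of $M$ through $\omega$ as quickly as desired.

\begin{theorem}\label{T:1}
Let $\cN$ be K\"ahler--Einstein with nonzero scalar curvature, let
$\omega$ satisfy {\rm(G1)} and {\rm(G2)}, and let $T>0$. Given
$u_0,u_1\in C^\infty(M;\cN)$, there exist a smooth control $f$ and a
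solution $u\in C^\infty([0,T]\times M;\cN)$ of \eqref{SMF} with
\[
u(0,\cdot)=u_0\quad\text{and}\quad u(T,\cdot)=u_1
\]
if and only if $u_0$ and $u_1$ are homotopic.
\end{theorem}

The admissible targets include projective spaces, Grassmannians,
hyperbolic surfaces and, with its Aubin--Yau metric \cite{Yau}, every
compact complex manifold with ample canonical bundle. The target need
not be complete. Replacing it by an open subset, one can thus confine
$u$ to any neighborhood of the image of a given homotopy. A boundary
control result follows as well.

\begin{theorem}\label{T:2}
Let $\cN$ be as above, let $D\subset\R^d$ be a closed ball and let
$T>0$. Any two maps in $C^\infty(D;\cN)$ are the end states of a
smooth solution of \eqref{SM} on $[0,T]\times D$.
\end{theorem}

The curvature hypothesis cannot simply be dropped; see Remark
\ref{R:1}. We do not settle the case of a general compact K\"ahler
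target, nor whether (G2) can be removed.

Several other ingredients have precedents. The linear smoothing effect
of this dissipation was studied by Aloui \cite{Al}, and our multiplier
is of the type used by Doi \cite{Doi}. Sweeping the domain by a large
drift belongs to Coron's return method \cite{Cor}. Oscillating
controls combined with a degree argument appear in Agrachev and
Sarychev \cite{AS}, and the pairing of forward and backward
dissipative flows is due to Russell \cite{Rus}. That spin waves
displace a magnetic texture is known in physics \cite{YWW}. We correct
a high order expansion in the manner of Gu\`es \cite{Gu} and use a
normal form in the sense of Shatah \cite{Sh}.

Section \ref{S:2} sets up the equation and proves the linear
estimates. The waves are constructed in Section \ref{S:3}, where they
yield approximate controllability. Theorems \ref{T:1} and \ref{T:2}
are proved in Section \ref{S:4}.

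\section{Preliminaries and Linear Estimates}\label{S:2}

We first fix the paths along which waves will travel. Let
$x\notin\omega$ and let $\exp_p(r\sigma_0)$, $0\leq r\leq\ell$, be a
unit speed segment through $x$ as in (G2). The map $\exp_p$ is
injective and nonsingular on $[0,\ell]\sigma_0$, hence a
diffeomorphism nearby. Choose $0<r_0<r_1<r_2<\ell$ and a small closed
ball $\Sigma$ about $\sigma_0$ in the unit sphere of $T_pM$ (a point
if $d=1$) so that the polar coordinates $(r,\sigma)$ are valid near
the tube $[r_0,\ell]\times\Sigma$, and so that its {\em ends}
$\{r\leq r_1\}$ and $\{r\geq r_2\}$ lie in $\omega$. If
$\mathsf j\,dr\,d\sigma$ is the volume element, then
$\Delta r=\p_r\log\mathsf j$.

Take $\zeta_1\in C_0^\infty(r_0,\ell)$ equal to one on $[r_1,r_2]$,
and a smooth $\zeta_2$ supported in the interior of $\Sigma$ with
$\zeta_2(\sigma_0)=1$. We call the data
\[
b=\zeta_1(r)\zeta_2(\sigma)\,\mathsf j^{-1/2},\qquad Y=b^2\p_r,\qquad
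\cB=\supp\zeta_1\times\supp\zeta_2
\]
a {\em beam}. We also fix a smooth extension of $r$ from a
neighborhood of the tube to $M$. Observe that
\begin{equation}\label{FLUX}
2\p_rb+(\Delta r)b=0\quad\text{away from the ends},
\end{equation}
and that the flow of $Y$ carries $x$ into $\omega$ in finite time.

By compactness and (G1), there are finitely many beams
$Y_1,\dots,Y_{k_0}$, diffeomorphisms $\Psi_0=\mathrm{id}$ and
$\Psi_k=\exp(t_kY_k)$, and a function $\chi\in C_0^\infty(\omega)$,
$0\leq\chi\leq1$, with these properties:
\begin{itemize}
\item[(a)] $\chi>0$ on the ends of the beams;
\item[(b)] the sets $\Psi_k^{-1}(\{\chi>0\})$, $0\leq k\leq k_0$,
cover $M$;
\item[(c)] for some $\ell_0,c_0>0$, the mean of $\chi^2$ over every
geodesic of length $\ell_0$ is at least $c_0$.
\end{itemize}
These objects remain fixed, and we put $\Omega=M\setminus\supp\chi$.
For a smooth time-dependent vector field $X$, an {\em $X$-trajectory}
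is a smooth map $[0,T]\times M\to\cN$ which satisfies \eqref{DRIFT} on
$[0,T]\times\Omega$. A $0$-trajectory solves \eqref{SMF} with
$f:=\p_tu-J\tau(u)$.

Next we choose coordinates on the target. In a holomorphic chart let
$h_{i\bar j}$ be the matrix of the Hermitian metric and let
$\Gamma^m_{ij}=h^{m\bar q}\p_ih_{j\bar q}$. We regard $\Gamma(z)$ as a
symmetric complex bilinear map. The Einstein condition states that, for
a constant $\kappa\neq0$,
\begin{equation}\label{KE}
h^{j\bar l}\,\p_{\bar l}\Gamma^m_{ij}=-\kappa\,\delta^m_i .
\end{equation}
For $a\in\C^n$ write $\Gamma_{\bar a}=\bar a^l\p_{\bar l}\Gamma(0)$ and
$\Gamma_{\bar a\bar a}=\bar a^k\bar a^l\p_{\bar k}\p_{\bar l}\Gamma(0)$.

\begin{lemma}\label{L:CHART}
There are holomorphic charts $\Phi_p$, defined near $0\in T_p\cN$ and
smooth in $p\in\cN$, such that $\Phi_p(0)=p$, $d\Phi_p(0)=I$ and
$\Gamma(z)=\Gamma_{\bar z}+O(|z|^2)$. In these charts:
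\begin{itemize}
\item[(i)] The map $\Gamma_{\bar a}(a,\cdot)$ is Hermitian. The vector
field $a\mapsto i\Gamma_{\bar a}(a,a)$ is divergence free and tangent
to the spheres centered at $0$.
\item[(ii)] If $\langle\cdot\rangle$ is the mean in $a$ for a compactly
supported, unitarily invariant probability measure, then
\[
\langle\Gamma_{\bar a}(v,a)\rangle=-\frac\kappa n\langle|a|^2\rangle v,
\qquad\langle\Gamma_{\bar a\bar a}(a,a)\rangle=0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The symbols $\Gamma^m_{ij}$ are symmetric in $i,j$, and
$\p_k\Gamma^m_{ij}$ is symmetric in $i,j,k$ at a point where
$\Gamma=0$. Thus a quadratic and then a cubic change of coordinates
give $\Gamma(0)=0$ and $\p_k\Gamma(0)=0$. Locally this can be done
smoothly in $p$. For the inverse chart $\Xi_p$, a holomorphic map into
the vector space $T_p\cN$, the requirements read
\[
\Xi_p=0,\quad\p\Xi_p=I,\quad\nabla^{1,0}\p\Xi_p=0,\quad
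\nabla^{1,0}\nabla^{1,0}\p\Xi_p=0\qquad\text{at }p.
\]
They are affine in $\Xi_p$, so the local choices can be patched by a
partition of unity in $p$ and then inverted.

In a unitary basis we have $h(0)=I$, $dh(0)=0$ and
$\p_{\bar l}\Gamma^m_{ij}(0)=\p_i\p_{\bar l}h_{j\bar m}(0)$. Hence
$\Gamma_{\bar a}(a,\cdot)$ is Hermitian, which also gives the tangency.
Moreover $2\Gamma_{\bar a}(a,a)$ is the $\bar a$-gradient of the real
function $\p_i\p_{\bar l}h_{j\bar m}(0)a^ia^j\bar a^l\bar a^m$, so the
field in (i) is Hamiltonian.

Evaluating \eqref{KE} and its $\p_{\bar k}$-derivative at $0$ gives
\[
\sum_j\p_{\bar j}\Gamma^m_{ij}(0)=-\kappa\delta_i^m,\qquad
\sum_j\p_{\bar k}\p_{\bar j}\Gamma^m_{ij}(0)=0 .
\]
Now (ii) follows because
$\langle a^j\bar a^l\rangle=n^{-1}\langle|a|^2\rangle\delta_{jl}$ and
$\langle a^ia^j\bar a^k\bar a^l\rangle$ is a multiple of
$\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$.
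\end{proof}

Let $U:[0,T]\times M\to\cN$ be a smooth reference map. Equip the
Hermitian bundle $E=U(0)^*T\cN$ with the pullback connection $\nabla$
and the Laplacian $\Delta=-\nabla^*\nabla$. Parallel transport in $t$
gives unitary maps $\iota(t,x):E_x\to T_{U(t,x)}\cN$. Maps near $U$ are
then described by small sections $z$ of $E$ through
\begin{equation}\label{COORD}
u=\Phi_U(\iota z).
\end{equation}
It will matter that $E$ and $\nabla$ depend only on $U(0)$. Let
$\cE_X(z)$ denote $\p_tu-J\tau(u)-du(X)$ written in the chart
\eqref{COORD}, and put $\psi=\iota^{-1}dU$, where $d$ is the spatial
differential.

\begin{lemma}\label{L:EQ}
With coefficients smooth in $(t,x,z)$,
\begin{equation}\label{EQ}
\cE_X(z)=\p_tz-i\Delta z+\beta\cdot\nabla z
-i\Gamma(z)(\nabla z,\nabla z)+A(z)\cdot\nabla z+G(z).
\end{equation}
Here spatial indices are contracted in an orthonormal frame, each
$\beta_j$ is Hermitian, each $A_j(z)$ is complex linear, and
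\begin{gather*}
A_j(z)v=-2i\Gamma_{\bar z}(\psi_j,v)+A_j'(z,v)+O(|z|^2)v,\\
G(0)=\iota^{-1}\big(\p_tU-J\tau(U)-dU(X)\big),
\end{gather*}
with $A_j'$ complex bilinear.
\end{lemma}

\begin{proof}
At a given point use normal coordinates on $M$ and a unitary frame of
$E$ whose connection form vanishes there. Write \eqref{COORD} as
$u=\Phi(t,x,z)$. For $j\in\{t,1,\dots,d\}$ define $K_j$ by
$\p_j\Phi=d_z\Phi\,K_j$. It is holomorphic in $z$, with differential
$K_j'$. The components of $\p_ju$ are $p_j=\p_jz+K_j(z)$. Since the
connection of $\cN$ is torsion free, covariant differentiation along
$u$ is given by
\[
D_jv=\p_jv+K_j'(z)v+\Gamma(z)(p_j,v).
\]
Taking $z=0$ shows that $K_j'(0)$ is skew-Hermitian. We have
\[
\cE_X(z)=p_t-\sum_jX_jp_j-i\sum_jD_jp_j ,
\]
in which the coefficient of the term linear in $\p_jz$ is
\[
-X_j-2iK_j'(z)-2i\Gamma(z)(K_j(z),\cdot).
\]
It remains to expand at $z=0$, using $K_j(0)=\psi_j$.
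\end{proof}

Let $(w,v)$ be the real $L^2$ product of sections of $E$. Set
$\La=(1-\Delta)^{1/2}$, $\|w\|_k=\|\La^kw\|_{L^2}$ and $\|w\|=\|w\|_0$.
For integers $k\geq0$, solutions and sources will be measured in
\[
Z_k=C([0,T];H^k)\cap L^2(0,T;H^{k+1/2}),\qquad
W_k=L^2(0,T;H^{k-1/2}).
\]
Consider the dissipative operator
\begin{equation}\label{LIN}
\cL=\p_t-i\Delta+\beta\cdot\nabla+\cV+\chi\La\chi ,
\end{equation}
where $\beta$ is smooth and complex linear, and $\cV(t)$ is real linear
and smooth in $t$ as a bounded operator on each $H^k$.

\begin{proposition}\label{P:LIN}
There is $\delta_0>0$, depending only on $(E,\nabla)$ and $\chi$, with
the following property. If $|\beta-\beta^*|\leq\delta_0$, then for
$w_0\in H^k$ and $F\in W_k$ the problem $\cL w=F$, $w(0)=w_0$, has a
unique solution in $Z_k$, and
\begin{equation}\label{SMOOTH}
\|w\|_{Z_k}\leq C\big(\|w_0\|_k+\|F\|_{W_k}\big).
\end{equation}
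When $\beta$ is Hermitian, $C$ depends on $T,\beta,\cV$ only through an
upper bound for
\[
\int_0^T\big(1+\|\beta(t)\|_{C^{m}(M)}+\|\cV(t)\|_{H^k\to H^k}\big)\,dt,
\qquad m=m(k,d).
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be the unit speed geodesic leaving $x$ in the direction
$\xi\neq0$, let $\bar\chi(x,\xi)\geq c_0$ be the mean of $\chi^2$ over
$\gamma|_{[0,\ell_0]}$, and put
\[
q(x,\xi)=\frac1{\ell_0}\int_0^{\ell_0}(\ell_0-r)\chi^2(\gamma(r))\,dr .
\]
The derivative of $q$ along the Hamiltonian field of $|\xi|^2$ is
$2|\xi|(\bar\chi-\chi^2)$. For a large constant $C_1$, there is a
self-adjoint pseudodifferential operator $\cM\geq1$ of order zero with
scalar principal symbol $p=C_1-q\geq1$. For smooth $w$,
\[
\frac d{dt}(\cM w,w)+(\mathcal Pw,w)=2(\cL w-\cV w,\cM w),
\]
where $\mathcal P$ is self-adjoint of order one with principal symbol
\[
2|\xi|\bar\chi+2(p-1)\chi^2|\xi|+ip\,(\beta-\beta^*)\cdot\xi .
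\]
This is at least $\frac32c_0|\xi|$ if $\delta_0$ is small. By G\aa
rding's inequality,
\begin{equation}\label{ENERGY}
\frac d{dt}(\cM w,w)+c_0\|w\|_{1/2}^2
\leq\Theta(t)\|w\|^2+2(\cL w,\cM w)
\end{equation}
with $\Theta$ bounded. A Hermitian $\beta$ contributes to $\mathcal P$
only an operator of order zero, and in that case
$\Theta\leq C(1+\|\beta\|_{C^m}+\|\cV\|)$. Gronwall's inequality gives
\eqref{SMOOTH} for $k=0$. For general $k$ apply the same argument to
$\La^kw$. Indeed $\La^k$ commutes with $\Delta$ and has a scalar
principal symbol, so $[\cL-\cV,\La^k]$ has order $k$.

Any solution in $Z_k$ belongs to the space of $w\in L^2H^{k+1/2}$ with
$(\p_t-i\Delta)w\in W_k$. This space embeds in $Z_k$ and smooth
sections are dense in it, so the estimate holds there. On this space
the problem for $\p_t-i\Delta+\La$ is solved by eigenfunction
expansion. Since $\chi^2\leq1$, the estimate holds uniformly on the
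segment joining that operator to $\cL$. The method of continuity yields
existence.
\end{proof}

Reversing time and passing to the conjugate bundle gives the same
result for the backward problem with $-\chi\La\chi$ in place of
$\chi\La\chi$.

The operator $\cM$ and the constant $c_0$ in \eqref{ENERGY} do not
depend on $\beta$. We exploit this to treat large oscillating
coefficients. Fix a beam and a sign, and put
\begin{equation}\label{PHASE}
\phi=\pm r,\qquad\nu=\operatorname{grad}\phi,\qquad\la=\e^{-2},\qquad
\theta=\la\phi-\la^2t .
\end{equation}
Note that $|\nu|=1$ near $\cB$. Let $\cL_*$ be an operator \eqref{LIN}
with $\beta$ Hermitian and $\cV=0$, and let
\begin{equation}\label{LEPS}
\cL_\e=\cL_*+\la e^{2i\theta}\cC+R,\qquad
R=\e^{-1}(e^{i\theta}V_1+e^{3i\theta}V_3)+\e B'\cdot\nabla+V'.
\end{equation}
The coefficients are smooth real linear bundle maps which may depend on
$\e$. We assume that $\cC$ is antilinear and that $\cC,V_1,V_3$ are
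supported in $\cB$. We also assume bounds, uniform in $\e$, for
$\beta,\cC,V_1,V_3$ with all their spatial derivatives, and for
$\la^{-1}\p_t\cC$, $V'$, $B'$ and $\la^{-1}\nabla B'$.

\begin{proposition}\label{P:OSC}
There is $\delta_1>0$, depending only on $(E,\nabla)$, $\chi$ and
$\phi$, such that if $|\cC|\leq\delta_1$, then for all small $\e$ and
all smooth $w$ with $w(0)=0$,
\[
\|w\|_{Z_0}\leq C\|\cL_\e w\|_{W_0},
\]
with $C$ independent of $\e$.
\end{proposition}

\begin{proof}
Call a family of operators $R_\e(t)$ {\em negligible} if
\[
|(R_\e w,v)|\leq C\big(\e\|w\|_{1/2}\|v\|_{1/2}
+\|w\|_{1/2}\|v\|+\|w\|\|v\|_{1/2}\big).
\]
In this proof $O(\cdot)$ refers to the operator norm on $L^2$.

\smallskip\noindent{\it (Step 1: $R$ is negligible.)}
Put $\|v\|_{1/2,\la}=\|(\la^2-\Delta)^{1/4}v\|$, so that
\begin{equation}\label{NORMS}
\|v\|_{1/2}\leq\|v\|_{1/2,\la}\leq\|v\|_{1/2}+\la^{1/2}\|v\| .
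\end{equation}
By interpolation, a bundle map $B$ with $|B|+\la^{-1}|\nabla B|\leq C$
is uniformly bounded for this norm. Hence
\[
|(\e B\cdot\nabla w,v)|\leq C\e\|w\|_{1/2}\|v\|_{1/2,\la},
\]
so $\e B\cdot\nabla$ and its adjoint are negligible. This covers
$\e B'\cdot\nabla$. It also covers the terms with $k=1,3$, because
\[
\e^{-1}e^{ik\theta}V_kw=\frac{\e}{ik}
\big(\nabla_\nu(e^{ik\theta}V_kw)-e^{ik\theta}\nabla_\nu(V_kw)\big).
\]
The term $V'$ is $O(1)$.

\smallskip\noindent{\it (Step 2: a normal form.)}
Define
\[
P=(\la^2-\Delta)^{-1},\qquad\tilde P=(\la^2+\Delta)P=1+2\Delta P,
\]
\[
\cT=-i\la e^{i\theta}\cC Pe^{-i\theta},\qquad
\mathcal U=\la e^{i\theta}\cC\tilde Pe^{-i\theta}.
\]
Both $\cT$ and $\cT^*$ have norm at most $C\la^{-1}$ for $\|\cdot\|$
and for $\|\cdot\|_{1/2,\la}$. By \eqref{NORMS} they have norm at most
$C\e$ on $H^{\pm1/2}$. With $\varpi=|\nu|^2-1$,
\[
e^{-i\theta}(\p_t-i\Delta)e^{i\theta}=\mathcal H+i(\la^2\varpi-\Delta),
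\qquad\mathcal H=\p_t+\la(2\nabla_\nu+\Delta\phi).
\]
We have $\nabla^jP=O(\la^{j-2})$ for $j\leq2$, and
$[S,P]=P[S,\Delta]P$ for differential operators $S$. Since
$\varpi\cC=0$, it follows that
\[
[\mathcal H,\cC P]=O(\la^{-1}),\quad[\Delta,\cC]P=O(\la^{-1}),\quad
\cC P\varpi=\cC[P,\varpi]=O(\la^{-3}).
\]
As $\cC$ anticommutes with $i$, we obtain
\[
[\p_t-i\Delta,\cT]=-2\la e^{i\theta}\cC\Delta Pe^{-i\theta}+O(1)
=\la e^{2i\theta}\cC-\mathcal U+O(1).
\]
Therefore
\begin{equation}\label{NF}
\cL_*(1+\cT)=(1+\cT)\cL_\e-\mathcal U+R',
\end{equation}
where
\[
R'=-(1+\cT)R-\la\cT e^{2i\theta}\cC
+[\beta\cdot\nabla+\chi\La\chi,\cT]+O(1).
\]
Step 1 and the bounds for $\cT$ and $\cT^*$ show that $R'$ is
negligible.

\smallskip\noindent{\it (Step 3: the resonant part.)}
Direct computation gives
\[
\tilde Pe^{\pm i\theta}w=Pe^{\pm i\theta}
\big(\Delta\pm2i\la\nabla_\nu\pm i\la\Delta\phi-\la^2\varpi\big)w .
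\]
One integration by parts shows that
$\la\|Pe^{\pm i\theta}\Delta w\|\leq C_2\|w\|_1$. Here and below $C_2$
depends only on $(E,\nabla)$ and $\phi$. Thus
\[
\|\la\tilde Pe^{\pm i\theta}w+\la^3P\varpi e^{\pm i\theta}w\|
\leq C_2\|w\|_1 .
\]
Use this with $\cC P\varpi=O(\la^{-3})$, and with
$\mathcal U^*=\la e^{i\theta}\tilde Pe^{i\theta}\cC^*$ and
$\varpi\cC^*=0$. The result is
\[
\|\mathcal Uw\|+\|\mathcal U^*w\|\leq C_2\delta_1\|w\|_1+C\|w\|
\leq2C_2\delta_1\|(\la_0^2-\Delta)^{1/2}w\|
\]
for some large $\la_0$ independent of $\e$. By duality and
interpolation,
\[
|(\mathcal Uw,v)|\leq2C_2\delta_1\|w\|_{1/2,\la_0}\|v\|_{1/2,\la_0}.
\]

Now apply \eqref{ENERGY} to $\cL_*$ and $\tilde w=(1+\cT)w$. For small
$\e$, the norms of $w$ and $\tilde w$ in $L^2$ and in $H^{1/2}$ agree
up to a factor two. By \eqref{NF}, the right side of \eqref{ENERGY} is
at most
\[
(C_3\delta_1+C\e)\|\tilde w\|_{1/2}^2
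+C\big(\|\tilde w\|+\|\cL_\e w\|_{-1/2}\big)\|\tilde w\|_{1/2},
\]
where $C_3$ depends only on $C_2$ and $\cM$. Take
$\delta_1=c_0/(4C_3)$. The inequalities of Young and Gronwall finish
the proof.
\end{proof}

\section{Approximate Controllability}\label{S:3}

Fix an even integer $s>d+6$. Distances between maps in $H^s$ are
measured through a fixed embedding of $\cN$ in a Euclidean space. A
{\em family} of smooth objects is one depending continuously, in the
$C^\infty$ topology, on a parameter in a compact metric space. The
parameter is usually suppressed, and all estimates are uniform in it.

We begin with a contraction argument, stated in a form which will also
serve in Section \ref{S:4}. Let
\[
\cL_0=\p_t-i\Delta+\beta\cdot\nabla+V,
\]
with $\beta$ as in Proposition \ref{P:LIN} and $V$ a smooth real linear
bundle map. Let $S^\pm F$ solve $(\cL_0\pm\chi\La\chi)w=F$, with
$S^+F(0)=0$ and $S^-F(T)=0$. For real $\eta\in C^\infty([0,T])$ put
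\[
\cR=\eta S^++(1-\eta)S^-,\qquad\cK=\eta'(S^+-S^-).
\]
Then $\cK$ maps $W_k$ into $W_{k+1}$, and
\begin{equation}\label{PARAM}
\cL_0\cR F=F+\cK F\quad\text{on }\Omega .
\end{equation}
Let $\Pi$ be an orthogonal projection of $W_s$ onto a finite
dimensional space of smooth sections, and assume
$\|(1-\Pi)\cK\|_{W_s\to W_s}\leq1/2$. Finally let
$\cQ(w)=Q(t,x,w,\nabla w)$, where $Q(t,x,w,p)$ is smooth and vanishes
to second order at $(w,p)=0$.

\begin{proposition}\label{P:FIX}
Let $\mu\geq1$ bound the norms of $\cR:W_k\to Z_k$ for $k\leq s$, as
well as the derivatives of $Q$ in $(x,w,p)$ of order at most $s+3$ on
$\{|w|+|p|\leq1/\mu\}$. There are $c,C>0$, independent of $\mu$ and
$T$, such that for smooth $w_*,F_*$ with
$\|w_*\|_{Z_s}+\|F_*\|_{W_s}\leq c\mu^{-3}$, the equation
\begin{equation}\label{FIX}
F+(1-\Pi)\cK F+\cQ(w_*+\cR F)=F_*
\end{equation}
has a smooth solution satisfying
\[
\|F\|_{W_s}\leq C\big(\|F_*\|_{W_s}+\mu\|w_*\|_{Z_s}^2\big).
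\]
Families of coefficients and data give families of solutions.
\end{proposition}

\begin{proof}
When $\|w\|_s,\|v\|_s\leq c/\mu$, the Moser inequalities give
\begin{align*}
\|\cQ(w)-\cQ(v)\|_{s-1/2}
&\leq C\mu(\|w\|_s+\|v\|_s)\|w-v\|_{s+1/2}\\
&\quad+C\mu(\|w\|_{s+1/2}+\|v\|_{s+1/2})\|w-v\|_s .
\end{align*}
Consequently
\[
\|\cQ(w)-\cQ(v)\|_{W_s}\leq
C\mu(\|w\|_{Z_s}+\|v\|_{Z_s})\|w-v\|_{Z_s}.
\]
On the ball $\|F\|_{W_s}\leq8c\mu^{-3}$, the section $w=w_*+\cR F$
obeys $\|w\|_{Z_s}\leq9c\mu^{-2}$. For small $c$, the map
$F\mapsto F_*-(1-\Pi)\cK F-\cQ(w)$ therefore preserves this ball and
has Lipschitz constant at most $3/4$. This proves existence and the
estimate.

For regularity, suppose $F\in W_{k+j}$ with $k\geq s$ even and
$j\in\{0,1\}$. Then $w\in Z_{k+j}$. The Leibniz rule gives
\[
\La^k\cQ(w)=B\cdot\nabla\La^kw+R_k,\qquad B=\p_pQ(t,x,w,\nabla w).
\]
Each term of $R_k$ is a smooth function of $(t,x,w,\nabla w)$ times
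derivatives of $w$ of order at most $k$, and at most one of these has
order greater than $k/2+1$. The other factors lie in $L^\infty C^2$
since $k>d+6$. Hence $R_k\in W_{j+1}$. Also
\[
[\La^k,S^\pm]F=S^\pm[\cL_0\pm\chi\La\chi,\La^k]S^\pm F\in Z_{j+1}.
\]
Applying $\La^k$ to \eqref{FIX}, we find that $\La^kF\in W_j$ satisfies
\[
(1+B\cdot\nabla\cR)\La^kF\in W_{j+1}.
\]
On each of $W_0,W_1,W_2$, the norm of $B\cdot\nabla\cR$ is at most
\[
C\mu\|B\|_{L^\infty C^2}\leq C\mu^2\|w\|_{Z_s}\leq1/2,
\]
independently of $k$. The Neumann series gives $F\in W_{k+j+1}$. By
induction $F$ lies in every $W_k$. Then $S^\pm F$, and by \eqref{FIX}
also $F$, are continuous in time with values in $C^\infty$. Since
$S^\pm$ gains a time derivative on such functions, $F$ is smooth.

By \eqref{SMOOTH} and the resolvent identity, $S^\pm:W_k\to Z_k$
depends continuously on the coefficients in operator norm. For a
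family, the fixed point is thus continuous in $W_s$. The preceding
bounds are uniform, so it is continuous in $C^\infty$.
\end{proof}

In this section we take $\eta=1$, $\Pi=0$ and $w_*=0$. The proposition
then provides a smooth $w=S^+F$ such that
\begin{equation}\label{FWD}
\cL_0w+\cQ(w)=F_*\ \text{ on }\Omega,\qquad w(0)=0,\qquad
\|w\|_{Z_s}\leq C\mu\|F_*\|_{W_s}.
\end{equation}

The next proposition trades a small part of the drift for a wave. The
essential point is that the permitted size $\rho_0$ depends neither on
the remaining drift nor on the derivatives of the trajectory for $t>0$.

\begin{proposition}\label{P:WAVE}
Given $u_0\in C^\infty(M;\cN)$ and a compact set $\cN_0\subset\cN$,
there is $\rho_0>0$ with the following property. Let $T>0$, let $X$ be
a smooth vector field, let $Y$ be one of the beams, and let
$\rho\in C_0^\infty(0,T)$ be real with $|\rho|\leq\rho_0$. Let $U$ be a
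family of $(X\pm\rho^2Y)$-trajectories with values in $\cN_0$ and
$U(0)=u_0$. Then for small $\e$ there are families of $X$-trajectories
$u^\e$ with $u^\e(0)=u_0$ such that, as $\e\to0$,
\[
u^\e\to U\ \text{ uniformly},\qquad u^\e(T)\to U(T)\ \text{ in }H^s .
\]
\end{proposition}

\begin{proof}
We use the coordinates \eqref{COORD} and the notation \eqref{PHASE}.
Choose the sign of $\phi$ so that $\sgn(\kappa)b^2\nu=\pm Y$. By Lemma
\ref{L:EQ},
\begin{equation}\label{G0}
G(0)=\sgn(\kappa)\rho^2b^2\,\psi(\nu)\quad\text{on }\Omega .
\end{equation}
Fix a Diophantine vector $\alpha\in\R^{2n}$. We look for a profile
$z(\e,t,x,\theta,\vt)$, with $(\theta,\vt)\in\T\times\T^{2n}$, to be
evaluated at $\theta=\la\phi-\la^2t$ and $\vt=\la\alpha t$. On
profiles, the derivatives in \eqref{EQ} act as
\[
\p_t-\e^{-4}\p_\theta+\e^{-2}\alpha\cdot\p_\vt
\qquad\text{and}\qquad
\nabla^\e=\nabla+\e^{-2}d\phi\,\p_\theta .
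\]
Write $\langle\cdot\rangle$ for the mean in $\vt$, and put
$\cL_1=\p_t-i\Delta+\beta\cdot\nabla$. If $k=0$, or if $y(t,x,\vt)$ is
supported in $\cB$, the first three terms of \eqref{EQ} send
$ye^{ik\theta}$ to $e^{ik\theta}$ times
\begin{equation}\label{HARM}
\e^{-4}i(k^2-k)y+\e^{-2}\big(\alpha\cdot\p_\vt
+k(2\nabla_\nu+\Delta\phi+i\beta\cdot\nu)\big)y+\cL_1y .
\end{equation}

\smallskip\noindent{\it (Step 1: the leading amplitude.)}
Regard $[-\pi,\pi]^{2n}\subset\C^n$ as a fundamental domain of
$\T^{2n}$ and set $e_0(\vt)=\zeta(|\vt|)\vt$, where
$\zeta\in C_0^\infty(0,1)$ is real and normalized by
$\langle|e_0|^2\rangle=n/(2|\kappa|)$. The distribution of $e_0$ under
Haar measure is unitarily invariant. Using a unitary frame of $E$ over
the tube, define a section $\mathsf e(t,x,\vt)$ there by
\begin{equation}\label{POL}
(\alpha\cdot\p_\vt+2\nabla_\nu+i\beta\cdot\nu)\mathsf e
+i\rho^2b^2\Gamma_{\bar{\mathsf e}}(\mathsf e,\mathsf e)=0,\qquad
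\mathsf e|_{r=r_0}=e_0 .
\end{equation}
Along characteristics this is an ordinary differential equation in
$r$, with $t$ and $\sigma$ as parameters and with coefficients
independent of $\vt$. By Lemma \ref{L:CHART}(i), and since $\beta$ is
Hermitian, its flow on $\C^n$ preserves the norm and Lebesgue measure.
It is thus defined on the whole tube and preserves the uniform measure
on each sphere. The characteristics merely translate $\vt$. Hence
$\mathsf e(t,x,\cdot)$ has the same distribution as $e_0$ at every
$(t,x)$.

Put $a=\rho b\,\mathsf e$ and $z=\e ae^{i\theta}$. The expansion of
$\cE_X(z)$ starts with
\[
\e^{-1}e^{i\theta}\big[(\alpha\cdot\p_\vt+2\nabla_\nu+\Delta\phi
+i\beta\cdot\nu)a+i\Gamma_{\bar a}(a,a)\big],
\]
which vanishes on $\Omega$ by \eqref{FLUX} and \eqref{POL}. At order
$\e^0$, the part independent of $\theta$ is
\begin{equation}\label{FORCE}
G(0)+2\Gamma_{\bar a}(\psi(\nu),a)+\tfrac i2\Gamma_{\bar a\bar a}(a,a).
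\end{equation}
By Lemma \ref{L:CHART}(ii) and \eqref{G0}, its mean in $\vt$ vanishes
on $\Omega$. Finally, $z$ is invariant under
$(\e,\theta)\mapsto(-\e,\theta+\pi)$, so $\e^je^{ik\theta}$ occurs in
$\cE_X(z)$ only when $j+k$ is even.

\smallskip\noindent{\it (Step 2: the correctors.)}
We consider profiles which are polynomials in $\e$ and
$e^{\pm i\theta}$ with smooth coefficients, vanish at $t=0$, are
independent of $(\theta,\vt)$ outside $\supp\rho\times\cB$, and satisfy
\begin{equation}\label{FORM}
z=\e ae^{i\theta}+O(\e^2),\qquad
\nabla^\e z=i\e^{-1}ae^{i\theta}d\phi+O(\e).
\end{equation}
For such $z$, the function $\e^4\cE_X(z)$ is smooth near $\e=0$, and
its Taylor coefficients are trigonometric polynomials in $\theta$.
Write formally $\cE_X(z)=\sum_k\cE_ke^{ik\theta}$. We claim that for
each $m\geq2$ one can achieve, on $\Omega$ and in the sense of formal
series,
\begin{equation}\label{HM}
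\cE_X(z)=O(\e^{m-2}),\qquad\cE_1=O(\e^{m-1}),\qquad
\langle\cE_0\rangle=O(\e^m).
\end{equation}
Step 1 is the case $m=2$.

By \eqref{FORM} and Lemma \ref{L:CHART}, the linearization at $z$ of
the last three terms of \eqref{EQ} is
\begin{equation}\label{LINZ}
(B_0+\e B')\cdot\nabla^\e+\e^{-2}e^{2i\theta}\cC
+\e^{-1}(e^{i\theta}V_1+e^{3i\theta}V_3)+V',
\end{equation}
where
\[
B_0=2\Gamma_{\bar a}(a,\cdot)\,\nu,\qquad\cC w=i\Gamma_{\bar w}(a,a),
\]
and $V_1,V_3$ are defined by
\[
(e^{i\theta}V_1+e^{3i\theta}V_3)w
=ie^{2i\theta}d^2\Gamma(0)[ae^{i\theta},w](a,a)
+ie^{i\theta}\big(dA(0)[w]\cdot\nu\big)a .
\]
The maps $B_0,\cC,V_1,V_3$ are independent of $(\e,\theta)$ and vanish
where $a$ does, and $B_0$ is Hermitian. The maps $B',V'$ are smooth in
$(\e,t,x,\theta,\vt)$.

Assume \eqref{HM} and add to $z$ the profile
\[
y=\e^my_0+\e^{m+1}y_1e^{i\theta}
+\e^{m+2}\sum_{k\neq0,1}y_ke^{ik\theta},
\]
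where $y_0=y_*(t,x)+\tilde y_0$ and $\langle\tilde y_0\rangle=0$. Since
$y=O(\e^m)$ and $\nabla^\e y=O(\e^{m-1})$, this preserves \eqref{FORM}.
The terms of $\cE_X(z+y)$ which are at least quadratic in $y$ are
$O(\e^{2m-1})$, hence $O(\e^{m+1})$, with two exceptions. These are
multiples of
\[
d^2\Gamma[y,y](\nabla^\e z,\nabla^\e z)\qquad\text{and}\qquad
d\Gamma[y](\nabla^\e z,\nabla^\e y).
\]
Their leading parts have order $\e^{2m-2}$, with $2m-2\geq m$, and
contain only the harmonic $e^{2i\theta}$. None of these terms affects
\eqref{HM} at level $m+1$.

The remaining terms are read from \eqref{HARM} and \eqref{LINZ}. Let
$g_k$ be the coefficient of $\e^{m-2}$ in $\cE_k$ for $k\neq1$. Let
$g_1$ be that of $\e^{m-1}$ in $\cE_1$, and $g_*$ that of $\e^m$ in
$\langle\cE_0\rangle$. Adding $y$ changes nothing below order
$\e^{m-2}$. At order $\e^{m-2}$ it changes neither $\cE_1$ nor
$\langle\cE_0\rangle$, and at order $\e^{m-1}$ it changes only $\cE_1$
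and $\cE_3$. It therefore suffices to solve on $\Omega$
\begin{align}
\alpha\cdot\p_\vt\tilde y_0&=\langle g_0\rangle-g_0,\label{C1}\\
i(k^2-k)y_k&=-g_k-\delta_{k2}\,\cC y_0\qquad(k\neq0,1),\label{C2}\\
\big(\alpha\cdot\p_\vt+2\nabla_\nu+\Delta\phi
+i(\beta+B_0)\cdot\nu+\cC\big)y_1&=-g_1-V_1y_0,\label{C3}\\
\cL_1y_*+\langle B_0\cdot\nabla y_0\rangle
+\langle l(y_0,y_1,y_2)\rangle&=-g_*,\label{C4}
\end{align}
where $l$ is a smooth real linear bundle map. Note that
$\langle g_0\rangle=0$ on $\Omega$.

Equation \eqref{C1} has a smooth solution because $\alpha$ is
Diophantine. Given $y_*$, equation \eqref{C2} determines the finitely
many nonzero $y_k$. We integrate \eqref{C3} along characteristics in
the tube, with zero data at $r=r_0$, and multiply the result by
$\zeta_1$. This gives a section $y_1$ supported in
$\supp\rho\times\cB$ which solves \eqref{C3} away from the ends, hence
on $\Omega$.

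The sections $y_1,y_2$ depend affinely on $y_*$, at each fixed time,
through multiplications and integrations in $r$ against smooth kernels.
These operations are bounded on every $H^k$. After adding
$\chi\La\chi y_*$, which vanishes on $\Omega$, equation \eqref{C4} is
thus of the form covered by Proposition \ref{P:LIN}, with Hermitian
first order coefficient $\beta+\langle B_0\rangle$. It has a smooth
solution with $y_*(0)=0$. All components of $y$ other than $y_*$ are
supported in $\supp\rho\times\cB$. The induction is complete, and each
of its operations preserves families.

\smallskip\noindent{\it (Step 3: the exact solution.)}
Let $z^\e$ be the evaluation of a profile satisfying \eqref{HM}. By
Taylor's formula, $\cE_X(z^\e)=-F_*$ on $\Omega$ for a smooth section
$F_*$ with
\[
\|F_*\|_{W_s}\leq C_m\e^{m-2-2s}.
\]
Write $\cE_X(z^\e+w)=\cE_X(z^\e)+\cL_0w+\cQ(w)$. By \eqref{LINZ}, the
operator $\cL_\e=\cL_0+\chi\La\chi$ has the form \eqref{LEPS}, with
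$\beta+B_0$ in place of $\beta$. The required bounds hold because
$\vt=\la\alpha t$ does not depend on $x$. Moreover
\[
|\cC|\leq C(\cN_0)\,\rho_0^2\,\max b^2\,\max|e_0|^2 .
\]
We fix $\rho_0$ so that this is at most $\delta_1$ for every beam and
both signs. Since $E=u_0^*T\cN$, the choice depends only on $u_0$ and
$\cN_0$.

The first order coefficient of $\cL_\e$ is Hermitian up to $O(\e)$, so
$S^+$ exists by Proposition \ref{P:LIN}. By Proposition \ref{P:OSC} it
is bounded from $W_0$ to $Z_0$ uniformly in $\e$. For $w=S^+F$ and
$k\geq1$ we have
\[
\La^kw=S^+\big(\La^kF+[\cL_\e,\La^k]w\big),\qquad
\|[\cL_\e,\La^k]w\|_{W_0}\leq C_m\e^{-\gamma_k}\|w\|_{Z_{k-1}}.
\]
The exponent $\gamma_k$ does not depend on $m$, since the commutator is
bounded by a fixed number of spatial derivatives of the coefficients,
each of which costs at most $\e^{-2}$. The derivatives of $Q$ are
bounded in the same way. By induction on $k$, Proposition \ref{P:FIX}
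applies with $\mu=C_m\e^{-\gamma}$ and $\gamma$ independent of $m$.

Choose $m>3\gamma+2s+2$. For small $\e$, \eqref{FWD} gives a smooth
$w$ with $w(0)=0$, $\cE_X(z^\e+w)=0$ on $\Omega$ and
$\|w\|_{Z_s}\to0$. We have $|z^\e|\leq C\e$, and
$\|z^\e(T)\|_s\leq C\e^2$ because $T\notin\supp\rho$. Hence
$u^\e=\Phi_U(\iota(z^\e+w))$ has the required properties.
\end{proof}

\begin{proposition}\label{P:APP}
Let $H:[0,1]\times M\to\cN$ be a family of smooth homotopies with
$H(0)=u_0$, and let $\e_0>0$. For every sufficiently small $\delta>0$
there is a family of $0$-trajectories $u$ on $[0,\delta]$ with
\[
u(0)=u_0\quad\text{and}\quad\|u(\delta)-H(1)\|_{H^s}<\e_0 .
\]
\end{proposition}

\begin{proof}
\noindent{\it (Step 1: pure transport.)}
Let $\xi_0,\dots,\xi_{k_0}$ be a partition of unity subordinate to the
cover (b). Set $v_{-1}=u_0$ and
\[
v_k(x)=H\big(\xi_0(x)+\dots+\xi_k(x),x\big),
\]
so that $v_{k_0}=H(1)$. We pass from $v_{k-1}$ to $v_k$ in three moves,
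\[
v_{k-1}\ \to\ v_{k-1}\circ\Psi_k^{-1}\ \to\ v_k\circ\Psi_k^{-1}\ \to\ v_k .
\]
The first and third are compositions with the flow of $Y_k$, and are
absent for $k=0$. The second increases the coefficient of $\xi_k$ from
$0$ to $1$. It is stationary outside
$\Psi_k(\supp\xi_k)\subset\{\chi>0\}$. Parametrize each move so that
its speed is the square of a smooth compactly supported function. We
obtain a family of smooth paths $U$ on $[0,1]$, from $u_0$ to $H(1)$,
with
\begin{equation}\label{KIN}
\p_tU=dU(X)\ \text{ on }\Omega,\qquad X=\sum_l\pm\rho_l(t)^2Y_{k(l)} .
\end{equation}
The sum is finite and independent of the parameter, and
$\rho_l\in C_0^\infty(0,1)$. Let $\cN_0$ be a compact neighborhood of
the images of these paths.

\smallskip\noindent{\it (Step 2: restoring the dispersion.)}
Take $U(t/\delta)$ as reference map and put
$X^\delta(t)=\delta^{-1}X(t/\delta)$. By \eqref{KIN}, the derivative
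$\p_t-X^\delta$ annihilates the base point of the chart \eqref{COORD}
on $\Omega$, so there it acts only on $\iota z$. Thus on $\Omega$
\[
\cE_{X^\delta}(z)=\p_tz-i\Delta z+(\beta'-X^\delta)\cdot\nabla z
+(V+\delta^{-1}V')z+\cQ(z)-F_* .
\]
Here $\beta'$ is Hermitian, and $\beta',V,V',Q,F_*$ are defined on all
of $M$ and depend on $\delta$ only through the smooth variable
$t/\delta$.

The integral in Proposition \ref{P:LIN} is taken over $[0,\delta]$ and
is therefore bounded independently of $\delta$. So is the constant
$\mu$ of Proposition \ref{P:FIX}, while
$\|F_*\|_{W_s}\leq C\delta^{1/2}$. For small $\delta$, \eqref{FWD}
yields a family of $X^\delta$-trajectories which start from $u_0$, take
values in the interior of $\cN_0$, and end within $\e_0/2$ of $H(1)$.

\smallskip\noindent{\it (Step 3: removing the drift.)}
Fix such a $\delta$, and let $\rho_0$ be given by Proposition
\ref{P:WAVE}. Dividing each term of $X^\delta$ into equal parts, write
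$X^\delta$ as a sum of $L$ fields $\pm\rho^2Y_k$ with
$|\rho|\leq\rho_0$. Remove them one at a time by Proposition
\ref{P:WAVE}. At each stage take $\e$ so small that the new family
stays in the interior of $\cN_0$ and the final state moves by less than
$\e_0/(2L)$. Neither $u_0$ nor $\cN_0$ changes, so the same $\rho_0$
serves at every stage. After $L$ stages the drift is zero.
\end{proof}

\section{Exact Controllability}\label{S:4}

Local exact control along a trajectory is usually deduced from unique
continuation for the linearized equation. We have no such property for
smooth time-dependent coefficients under (G1). Instead, the smoothing
effect reduces the problem to finitely many equations, and these are
solved by applying Proposition \ref{P:APP} to a family.

\begin{proposition}\label{P:EX}
Let $U$ be a $0$-trajectory on $[0,T_1]$ and let $u_0$ be a smooth map
homotopic to $U(0)$. For every sufficiently small $\delta>0$, the state
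$u_0$ is joined to $U(T_1)$ by a $0$-trajectory of duration $\delta$
followed by one of duration $T_1$.
\end{proposition}

\begin{proof}
In the coordinates \eqref{COORD} about $U$, the equation on $\Omega$
reads $\cL_0w+\cQ(w)=0$, with a Hermitian first order coefficient.
Take $\eta=1$ near $0$ and $\eta=0$ near $T_1$, so that $\cR F$
vanishes at both times. The operators $S^\pm$ are bounded from $W_s$
into
\[
L^2(0,T_1;H^{s+1/2})\cap H^1(0,T_1;H^{s-3/2}).
\]
By the Aubin--Lions lemma, $\cK$ is compact on $W_s$. We may therefore
choose $\Pi$ as required in Proposition \ref{P:FIX}. Let $\mathcal G$
be its range.

For a smooth section $\varphi$, let $w_\varphi$ solve
$(\cL_0+\chi\La\chi)w_\varphi=0$ with $w_\varphi(0)=\varphi$. For small
$\|\varphi\|_s$ and small $g\in\mathcal G$, apply Proposition
\ref{P:FIX} with
\[
w_*=\eta w_\varphi+S^-g,\qquad F_*=-\eta'w_\varphi .
\]
Denote the solution by $F(\varphi,g)$. It satisfies
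\begin{equation}\label{QUAD}
\|\Pi\cK F(\varphi,g)\|_{W_s}\leq
C_4\big(\|\varphi\|_s+\|g\|_{W_s}^2\big).
\end{equation}
Put $z_g=(S^-g)(0)$. By \eqref{PARAM} and \eqref{FIX}, the smooth
section $w=w_*+\cR F$ obeys
\begin{equation}\label{OBST}
\begin{gathered}
w(0)=z_g+\varphi,\qquad w(T_1)=0,\\
\cL_0w+\cQ(w)=g+\Pi\cK F(\varphi,g)\quad\text{on }\Omega .
\end{gathered}
\end{equation}

Let $\mathcal G_0$ be the closed ball of $\mathcal G$ about $0$ with a
small radius $\varrho\leq1/(2C_4)$. For $g\in\mathcal G_0$, follow a
fixed smooth homotopy from $u_0$ to $U(0)$ by the path
$t\mapsto\Phi_{U(0)}(tz_g)$, $0\leq t\leq1$. After reparametrization
this is a family of smooth homotopies. For every small $\delta$,
Proposition \ref{P:APP} provides a family of $0$-trajectories of
duration $\delta$ from $u_0$ to states
\[
\Phi_{U(0)}(z_g+\varphi_g),\qquad\|\varphi_g\|_s\leq\varrho^2,
\]
with $\varphi_g$ continuous in $g$. By \eqref{QUAD}, the continuous map
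$g\mapsto-\Pi\cK F(\varphi_g,g)$ sends $\mathcal G_0$ into itself.
Brouwer's theorem gives a fixed point. For this $g$, \eqref{OBST}
describes a $0$-trajectory from $\Phi_{U(0)}(z_g+\varphi_g)$ to
$U(T_1)$.
\end{proof}

It remains to adjust the duration and to smooth the junctions.

\begin{proof}[Proof of Theorem \ref{T:1}]
Necessity is clear, so let $u_0$ and $u_1$ be homotopic. Apply
Proposition \ref{P:APP} to the target $(\cN,-J)$ and the constant
homotopy at $u_1$, and reverse time. This gives $0$-trajectories of
arbitrarily small duration $T_1$ which end at $u_1$. By Proposition
\ref{P:EX}, there is a nonempty open interval $I\subset(0,T)$ such that
$u_0$ is joined to $u_1$, in any time belonging to $I$, by a
concatenation of $0$-trajectories.

The same argument joins $u_1$ to itself in some positive time
$T_2<|I|$. Then $T-jT_2\in I$ for some integer $j\geq0$. Appending $j$
such loops gives a concatenation $u$ from $u_0$ to $u_1$ of duration
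exactly $T$.

On $\Omega$, equation \eqref{SM} expresses all time derivatives of $u$
in terms of spatial ones. They therefore agree across each junction,
and $u$ is smooth on $[0,T]\times\Omega$. Choose
$\zeta\in C_0^\infty((0,T)\times\omega)$ equal to one near
$\{t'\}\times\supp\chi$ for every junction time $t'$. In the ambient
Euclidean space, let $\tilde u$ be a smooth map uniformly close to $u$,
and let $\pi$ be a tubular retraction onto $\cN$. Then
$\pi((1-\zeta)u+\zeta\tilde u)$ is smooth and has end states $u_0$ and
$u_1$. It solves \eqref{SM} outside a compact subset of
$[0,T]\times\omega$, and its defect is the control $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Place $D$ in a large flat torus $M$ and let $\omega=M\setminus D$.
Conditions (G1) and (G2) hold. Extend the two maps smoothly to a
slightly larger ball $D'$, and compose them with a smooth map
$M\to D'$ which is the identity on $D$. The resulting maps are
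homotopic to constants, hence to each other. Apply Theorem \ref{T:1}
and restrict the solution to $D$.
\end{proof}

\begin{remark}\label{R:1}
Theorem \ref{T:1} fails for the flat unit disc $\cN\subset\C$ whenever
$\overline\omega\neq M$. Indeed, for
$\zeta\in C_0^\infty(M\setminus\overline\omega)$ with integral one,
every solution of \eqref{SMF} satisfies
\[
\Big|\frac d{dt}\int_Mu\,\zeta\Big|
=\Big|\int_Mu\,\Delta\zeta\Big|\leq\|\Delta\zeta\|_{L^1}.
\]
Thus the constants $0$ and $1/2$ cannot be joined in a short time. With
the Poincar\'e metric on the same disc, and $\omega$ as in Theorem
\ref{T:1}, they can.
\end{remark}

\begin{remark}
The Einstein condition was used only to compute the mean of
\eqref{FORCE}. For a general K\"ahler target that mean involves
$\operatorname{Ric}(dU(\nu))$ and the gradient of the scalar curvature.
The averaged motion is then no longer composition with diffeomorphisms
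of $M$, and Step 1 in the proof of Proposition \ref{P:APP} does not
apply.
\end{remark}

\end{document}
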